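\documentclass[11pt]{amsart}
\usepackage{mathptmx}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,enumerate,hyperref}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\depth}{depth}
\newcommand{\D}{\mathcal{D}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\RG}{\mathbf{R}\Gamma}
\newcommand{\sRHom}{\mathbf{R}\mathcal{H}om}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{bigthm}{Theorem}
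\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newtheorem{question}[thm]{Question}
\newtheorem{convention}[thm]{Convention}
\numberwithin{equation}{section}

\begin{document}

\title[Riemann-Hilbert for formal power series rings]{On the Riemann-Hilbert correspondence for formal power series rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14F10, 13D45; Secondary 14F40, 32S60}
\keywords{Riemann-Hilbert correspondence, $\D$-modules, local cohomology, complete local rings, perverse sheaves}

\begin{abstract}
Let $R=\C[[x_1,\ldots,x_n]]$ and let $\D$ be its ring of differential operators. We prove a Riemann-Hilbert correspondence for $\D$: the holonomic complexes having regular singularities along every formal arc are anti-equivalent to a category of constructible sheaves, compatibly with inverse images, tensor products, duality, and local cohomology. The singularities are not assumed to be algebraic or convergent. For each of a cofinal family of stratifications of $\Spec(R)$, the corresponding sheaves live on a Whitney stratified germ of a smooth complex variety of dimension $n$. We show that every complete local $\C$-algebra with residue field $\C$ has a well-defined topological type, which computes its de Rham homology, its Hodge-de Rham spectral sequence, and its Lyubeznik numbers. We also show that the Lyubeznik numbers and the vanishing of local cohomology for an ideal in any regular local ring containing $\mathbb{Q}$ are realized by a complex algebraic singularity.
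\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{intro}

In \cite{switala}, Switala studies the de Rham homology and cohomology that Hartshorne \cite{derham} attached to a complete local ring $A$ of equicharacteristic zero. His tool is the theory of holonomic $\D$-modules over a formal power series ring, which Lyubeznik \cite{lyubeznik} had brought into the study of local cohomology. When $A$ is a completed local ring of a complex variety, this theory has a topological meaning. The Riemann-Hilbert correspondence turns local cohomology modules into perverse sheaves, whose stalks and costalks give the de Rham cohomology and the Lyubeznik numbers. Much work on local cohomology in characteristic zero rests on this dictionary \cite{GLS, RSW, RWZ, BBLSZ}.

For a general complete local ring there has been no such dictionary. Murayama points out in \cite[\S 5]{murayama} that no Riemann-Hilbert correspondence is available even for complete regular local $\mathbb{Q}$-algebras. The difficulty is that a formal hypersurface has no complex points other than the origin, and need not become convergent in any system of coordinates. In this paper we prove the correspondence for the ring $\C[[x_1,\ldots,x_n]]$, with no restriction on the singularities.

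We first recall the classical theorem. For a complex manifold $V$, write $D^b_{rh}(\D_V)$ for the derived category of bounded complexes with regular holonomic cohomology, and $D^b_c(V)$ for that of analytically constructible complexes of $\C$-spaces.

\begin{thm}[Kashiwara \cite{kashiwara}, Mebkhout \cite{mebkhout}; see also {\cite[Ch. V]{bjork2}}]\label{classical}
The functor $\Sol=\sRHom_{\D_V}(-,\OO_V)$ is an anti-equivalence from $D^b_{rh}(\D_V)$ to $D^b_c(V)$. It commutes with derived inverse images and tensor products. It carries holonomic duality to $\sRHom(-,\C_V)$, and the algebraic local cohomology complex of $\OO_V$ along a closed analytic subset $Z$ to $\C_Z$. A complex $N$ is concentrated in degree zero if and only if $\Sol(N)[\dim V]$ is perverse.
\end{thm}

If $V$ is a germ $(\C^{\ell},0)$, we write $\OO_V=\C\{y_1,\ldots,y_{\ell}\}$ and $\D_V$ for the stalks at the origin, and $D^b_c(V)$ for the direct limit of the constructible categories of the neighborhoods of $0$. By coherence, Theorem \ref{classical} holds for germs as well.

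Now let $R=\C[[x_1,\ldots,x_n]]$, with maximal ideal $\m$. Let $X=\Spec(R)$, with closed point $P$, and let $\D=\D(R,\C)$ be the ring of differential operators. Write $D^b_h(\D)$ for the derived category of bounded complexes with holonomic cohomology. An \emph{arc} is a local $\C$-algebra homomorphism $R\to\C[[t]]$. We call $M\in D^b_h(\D)$ \emph{regular} if, for every arc, the cohomology modules of $\C((t))\otimes^{\mathbf{L}}_R M$ are regular singular connections in the sense of Fuchs. The regular complexes form a triangulated subcategory $D^b_{rh}(\D)$.

On the topological side, a \emph{model} of $X$ is a germ $V=(\C^{\ell},0)$, of any dimension, together with a local $\C$-algebra homomorphism $\phi:\OO_V\to R$. A morphism of models is a holomorphic germ compatible with the maps to $R$. The models form a cofiltered category, and we put
\[
D^b_c(X)=\varinjlim_V D^b_c(V),
\]
the transition functors being inverse images. A property holds for \emph{sufficiently fine} $V$ if it holds for all $V$ mapping to some fixed model. An object $F$ is \emph{perverse} if $F[\dim V-n]$ is a perverse sheaf on all sufficiently fine $V$. A closed subset $Y\subset X$ defines an object $\C_Y$, obtained by lifting its equations to a model. Our main result is:

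\begin{bigthm}\label{thmA}
For every model $V$ and every $N\in D^b_{rh}(\D_V)$, the complex $\phi^*N=R\otimes^{\mathbf{L}}_{\OO_V}N$ is regular holonomic, and the rule $\phi^*N\mapsto\Sol(N)$ defines an anti-equivalence of triangulated categories
\[
\Sol_X:D^b_{rh}(\D)\longrightarrow D^b_c(X).
\]
\begin{enumerate}[(a)]
\item The functor $\Sol_X$ commutes with tensor products and with inverse images under arbitrary local $\C$-algebra homomorphisms of formal power series rings. It carries $\RG_Y(R)$ to $\C_Y$.
\item The functor $\Sol_X(-)[n]$ identifies regular holonomic modules with perverse objects. These modules are closed under subquotients, extensions, and duality. A holonomic complex is regular if and only if its cohomology modules are.
\end{enumerate}
\end{bigthm}

Once the singularities are fixed, the direct limit stabilizes, and the sheaves live on a single germ of dimension $n$. In section \ref{prelim} we define \emph{admissible stratifications} $\Sigma$ of $X$. A complex is \emph{$\Sigma$-smooth} if its derived restriction to every stratum has coherent cohomology, and a closed subset is \emph{$\Sigma$-closed} if it is a union of strata. Given finitely many holonomic complexes and closed subsets, there is an admissible $\Sigma$ for which they are all $\Sigma$-smooth and $\Sigma$-closed (Lemma \ref{admexist}).

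\begin{bigthm}\label{thmB}
Let $\Sigma$ be an admissible stratification of $X$. There exist a germ $(X',o)$ of a smooth complex algebraic variety of dimension $n$, a Whitney stratification $\Sigma'$ of this germ defined by algebraic subsets, and an anti-equivalence
\[
\Sol_{\Sigma}:D^b_{rh,\Sigma}(\D)\longrightarrow D^b_{\Sigma'}(X',o)
\]
from the $\Sigma$-smooth regular holonomic complexes to the germs of $\Sigma'$-constructible complexes in the classical topology. It commutes with tensor products and carries duality to $\sRHom(-,\C_{X'})$. A complex $M$ is a module if and only if $\Sol_{\Sigma}(M)[n]$ is perverse. Every $\Sigma$-closed set $Y$ determines a closed algebraic germ $Y'\subset X'$, with $P'=\{o\}$, such that $\Sol_{\Sigma}(\RG_Y(R))=\C_{Y'}$.
\end{bigthm}

\begin{example}\label{whitneyex}
The following variant of an example of Whitney shows how the extra variables of a model are used. Let $g(z)$ be a divergent series without constant term, and let $Y\subset\Spec\C[[x,y,z]]$ be defined by
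\[
xy(x-y)\bigl(x-(2+z)y\bigr)\bigl(x-(3+g(z))y\bigr)=0.
\]
The cross-ratios of the five branches along the singular curve determine $g$, so $Y$ is not isomorphic to the completion of any analytic germ. Replacing $g(z)$ by a fourth variable gives an equisingular family in $\C^4$, of which $Y$ is a formal transversal slice. The germ $Y'$ is homeomorphic to any holomorphic transversal slice of this family.
\end{example}

Applied to local cohomology, Theorem \ref{thmB} gives a topological description of the invariants of \cite{derham}, \cite{lyubeznik}, and \cite{switala}. Recall that if $Y=\Spec(R/I)$, the de Rham homology $H_i^{dR}(Y)=\mathbf{H}^{2n-i}_Y(X,\Omega_X^{\bullet})$ is the abutment of the Hodge-de Rham spectral sequence, in which $E_2^{n-p,n-q}=H^{n-p}_{dR}(H^{n-q}_I(R))$.

\begin{bigthm}\label{thmC}
Let $A=R/I$ be a complete local $\C$-algebra with residue field $\C$, and let $Y=\Spec(A)$. The homeomorphism type of the germ $(Y',o)$ constructed in Theorem \ref{thmB} depends only on the $\C$-algebra $A$. If $A$ is the completed local ring of an analytic germ, it is the homeomorphism type of that germ. Moreover, $Y'$ can be chosen so that the following hold, where $\omega_{Y'}$ is the topological dualizing complex and $K^q={}^p\mathcal{H}^{-q}(\omega_{Y'})$.
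\begin{enumerate}[(a)]
\item $H_i^{dR}(Y)\simeq H_i(Y',Y'\setminus o;\C)$ and $H^i_{P,dR}(Y)\simeq H^i(Y',Y'\setminus o;\C)$.
\item From $E_2$ on, the Hodge-de Rham spectral sequence for homology is the perverse spectral sequence
\[
E_2^{n-p,n-q}=\mathcal{H}^{-p}(K^q)_o\Rightarrow H_{p+q}(Y',Y'\setminus o;\C).
\]
\item The Lyubeznik number $\lambda_{p,q}(A)$ equals $\dim H^p_{\{o\}}(K^q)$, and the length of the $\D$-module $H^{n-q}_I(R)$ equals the length of the germ of $K^q$ as a perverse sheaf.
\end{enumerate}
\end{bigthm}

Since $Y'$ is algebraic, we also obtain a transfer principle, valid for any residue field.

\begin{bigthm}\label{thmD}
Let $I_1$ be a proper ideal of a regular local ring $R_1$ containing $\mathbb{Q}$. There exist a local ring $R'$ of a smooth complex variety at a closed point, with $\dim R'=\dim R_1$, and an ideal $I'\subset R'$ with the following properties. The quotients $R_1/I_1$ and $R'/I'$ have the same Betti numbers over $R_1$ and $R'$ and the same Lyubeznik numbers, and for every $q$ we have $H^q_{I_1}(R_1)=0$ if and only if $H^q_{I'}(R')=0$.
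\end{bigthm}

For instance, Dao and Takagi \cite{DT} proved that $\depth(R_1/I_1)\geq 3$ implies $H^q_{I_1}(R_1)=0$ for $q>\dim R_1-3$, provided that $R_1$ is essentially of finite type over a field (see also \cite[\S 1]{ma}). Theorem \ref{thmD} and the Auslander-Buchsbaum formula remove this proviso for rings containing $\mathbb{Q}$.

\begin{remark}\label{history}
The closest earlier work is of three kinds. Murayama \cite{murayama} combines N\'eron-Popescu desingularization with the classical correspondence to control the associated primes of local cohomology modules by an $\ell$-adic perverse sheaf; this does not give an equivalence of categories. Betti realizations of schemes and formal schemes over $\C((t))$ and $\C[[t]]$ have been constructed by Stewart and Vologodsky \cite{SV}, Berkovich \cite{berkovich}, and Achinger and Talpo \cite{AT}, and logarithmic connections on special fibers are treated in \cite{KN, achinger}. From this work we take the principle that the relevant topology is visible on the closed fiber of a resolution. Finally, the use of approximation theorems to place a singularity in an equisingular family goes back to Mostowski \cite{mostowski}, and was developed by Bilski, Parusi\'nski, and Rond \cite{BPR}, in proving that analytic germs are homeomorphic to algebraic ones.
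\end{remark}

The paper is organized as follows. Section \ref{prelim} contains preliminary material and the construction of admissible stratifications. In section \ref{models}, we show that $X$ is a formal normal slice of a Whitney stratification of any sufficiently fine model. In section \ref{slice}, we prove that restriction to such a slice is fully faithful on regular holonomic complexes. In section \ref{connections}, we prove that every regular connection on a stratum of $X$ comes from the model. These results are combined in section \ref{proofs} to give Theorems \ref{thmA} and \ref{thmB}. Theorems \ref{thmC} and \ref{thmD} are proved in section \ref{topology}.

\section{Holonomic $\D$-modules and stratifications}\label{prelim}

In this section we collect the algebraic and analytic results that we will use, and construct the stratifications appearing in Theorem \ref{thmB}.

\begin{convention}
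Modules over rings of differential operators are left modules. Tensor products and inverse images of objects of derived categories are derived. We use right modules only by way of the transposition $\partial_i\mapsto-\partial_i$.
\end{convention}

\subsection{Preliminaries on $\D$-modules}\label{dprelim}

References for this subsection are \cite[Ch. 2, 3]{bjork}, \cite{MNM}, and, for the formal identities, \cite[Ch. 1, 2]{hotta}. Let $O$ be a ring of formal or convergent power series over $\C$ in $\ell$ variables. Its ring $\D_O$ of differential operators is Noetherian of finite global dimension. The \emph{dual} of a bounded complex $M$ with finitely generated cohomology is $M^*=\RHom_{\D_O}(M,\D_O)[\ell]$, made into a complex of left modules by transposition. Up to isomorphism it does not depend on the coordinates. A finitely generated module $M$ is holonomic if and only if $M^*$ is concentrated in degree zero. On holonomic modules, duality is an exact involution that preserves supports. For any bounded complex $M'$ we have
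\begin{equation}\label{homformula}
\RHom_{\D_O}(M,M')\simeq O\otimes_{\D_O}(M^*\otimes_O M')[-\ell].
\end{equation}

For $O=R$, the de Rham cohomology of $M$ is $H^i_{dR}(M)=\Hom_{D^b(\D)}(R,M[i])$. The localization of a holonomic $\D$-module at an element of $R$ is holonomic. The local cohomology functor $\RG_Y$, computed by a \v{C}ech complex, therefore preserves $D^b_h(\D)$.

On a scheme $Z$ of finite type over $O$ we always use \emph{continuous} differentials. If $Z=\Spec O[w]/(g)$, then $\Omega_Z$ is generated by the differentials of the variables of $O$ and of the $w_j$, subject to the relations $dg=0$. By the chain rule, sheaves with integrable connection can be pulled back along morphisms lying over local homomorphisms of power series rings. Derived inverse images of $\D_O$-modules are computed with projective resolutions. We write $M|_Z$ for the derived inverse image of $M$ on a locally closed subscheme $Z$.

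Let $i:U\hookrightarrow X^{\circ}$ be a regular closed subscheme of codimension $c$ in an open subscheme of $X$. A \emph{connection} on $U$ is a coherent sheaf with an integrable connection. By the Jacobian criterion \cite[\S 30]{matsumura}, $U$ is locally defined by equations $z_1,\ldots,z_c$ that extend to a system of functions whose differentials are a basis of $\Omega_X$. The usual arguments then show that connections are locally free and that Kashiwara's equivalence holds. That is, every quasi-coherent $\D$-module on $X^{\circ}$ supported on $U$ has the form $i_+\E$, locally $\C[\partial_{z_1},\ldots,\partial_{z_c}]\otimes_{\C}\E$, for a unique $\D$-module $\E$ on $U$, and $(i_+\E)|_U=\E[c]$. Since $(\RG_UM)|_U=M|_U$, it follows that on $X^{\circ}$
\begin{equation}\label{kashiwaraeq}
\mathcal{H}^j(\RG_UM)\simeq i_+\mathcal{H}^{j-c}(M|_U).
\end{equation}

\begin{lem}\label{generic}
Let $M\in D^b_h(\D)$ and let $Z\subset X$ be an integral closed subscheme. There is a dense regular open subset $U\subset Z$ such that the cohomology sheaves of $M|_U$ are connections.
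\end{lem}

\begin{proof}
By \eqref{kashiwaraeq} we may assume that $M$ is a holonomic module supported on $Z$. Write $M=i_+\E$ near the generic point $\p$ of $Z$, and let $c$ be the height of $\p$. Choose a good filtration $F$ on $M$. Since $\gr M$ has dimension at most $n$ and $\dim R/\p=n-c$, the graded module $(\gr M)_{\p}$ has dimension at most $c$. The length of $(F_kM)_{\p}$ is therefore $O(k^c)$.

Suppose that $e_1,\ldots,e_h\in\E_{\p}$ are linearly independent over the residue field and lie in $(F_{k_0}M)_{\p}$. The elements $\partial_z^{\alpha}e_j$ with $|\alpha|\leq k$ generate a submodule of $(F_{k_0+k}M)_{\p}$ of length at least $h\binom{k+c}{c}$. Thus $h$ is bounded, and $\E_{\p}$ is finite-dimensional. As $M$ is finitely generated, $\E$ is generated under differential operators by a coherent subsheaf, which we may enlarge so that its stalk at $\p$ is $\E_{\p}$. On a dense open subset this subsheaf is stable under derivations, and hence equal to $\E$.
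\end{proof}

In particular, the $\C((t))$-spaces occurring in the definition of regularity are finite-dimensional. We call a connection on $U$ \emph{regular} if its inverse image is regular singular along every arc whose generic point maps into $U$. Subquotients of regular connections are regular, because this is true over $\C((t))$.

\subsection{Admissible stratifications}

A \emph{stratification} $\Sigma$ of $X$ is a chain of reduced closed subschemes
\[
X=X_n\supset X_{n-1}\supset\cdots\supset X_0=\{P\}\supset X_{-1}=\emptyset
\]
such that each $U_d=X_d\setminus X_{d-1}$ is regular and the closure of each component of $U_d$ has dimension $d$. These components are the \emph{strata}. Thus $M$ is $\Sigma$-smooth if all $\mathcal{H}^j(M|_{U_d})$ are connections. Since connections are locally free, a $\Sigma$-smooth holonomic complex is regular exactly when all these connections are regular.

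For a connection $\E$ on $U_d$, put $J_d(\E)=\RG(X\setminus X_{d-1},i_+\E)\in D^b(\D)$.

\begin{lem}\label{devissage}
Let $M$ be a $\Sigma$-smooth complex.
\begin{enumerate}[(a)]
\item $M$ belongs to the triangulated subcategory generated by the objects $J_d(\mathcal{H}^j(M|_{U_d}))$.
\item If $M|_{U_d}$ is a single connection $\E$ in degree zero and $M|_{U_e}=0$ for $e\neq d$, then $M\simeq J_d(\E)[d-n]$.
\end{enumerate}
\end{lem}

\begin{proof}
Both parts follow from \eqref{kashiwaraeq} and the exact triangles
\[
\RG_{X_{d-1}}M\to\RG_{X_d}M\to\RG(X\setminus X_{d-1},\RG_{X_d}M)\to.\qedhere
\]
\end{proof}

Resolution of singularities and principalization hold for schemes of finite type over $R$ \cite{hironaka}. For every $d\geq1$, we fix a projective morphism $p_d:W_d\to X_d$ that is an isomorphism over $U_d$, such that $W_d$ is regular and $B_d=W_d\setminus U_d$ is a divisor with simple normal crossings. By first blowing up $P$, we arrange that the reduced closed fiber of $W_d$ is a union of components of $B_d$. We put $W_0=\{P\}$ and $B_0=\emptyset$.

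\begin{definition}\label{admissible}
The stratification $\Sigma$ is \emph{admissible} if for all $0\leq e<d$ there is a projective morphism $p_{de}:W_{de}\to X_d$, with $W_{de}$ regular, such that:
\begin{enumerate}[(i)]
\item the image of $p_{de}$ contains $U_d$;
\item the scheme-theoretic preimage of $X_e$ is a divisor $\sum a_iG_i$, where $a_i>0$ and $\sum G_i$ has simple normal crossings;
\item every intersection of one or more of the $G_i$, viewed as a scheme over $X_e$, is smooth over the open subset $U_e$.
\end{enumerate}
We regard the $p_d$ and $p_{de}$ as part of the data of $\Sigma$.
\end{definition}

\begin{lem}\label{admexist}
Given finitely many holonomic complexes and closed subsets of $X$, there is an admissible stratification $\Sigma$ for which they are $\Sigma$-smooth and $\Sigma$-closed.
\end{lem}

\begin{proof}
Suppose that $X_n,\ldots,X_e$ have been constructed, with $\dim X_e\leq e$. For $d>e$, obtain $W_{de}$ by resolving the closure of $U_d$ and principalizing the ideal of $X_e$. The intersections of the $G_i$ are regular. Their fibers over the generic points of $X_e$ are therefore regular, and so smooth, as the characteristic is zero. Hence (iii) holds over a dense open subset of $X_e$.

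If $e>0$, choose a closed subset $X_{e-1}\subset X_e$ of dimension less than $e$ that contains $P$, the complement of this open set, the singular locus of $X_e$, and all components of $X_e$ of dimension less than $e$. Enlarge it to contain the components of dimension less than $e$ of $Y\cap X_e$ for each given closed set $Y$, and the loci excluded by Lemma \ref{generic} for each given complex. If $e=0$, the required conditions already hold at $P$.
\end{proof}

\subsection{Preliminaries from complex analysis}

Besides Theorem \ref{classical}, we need the following results.

\begin{thm}\label{analytic}
Let $V$ be a complex manifold and let $N\in D^b_{rh}(\D_V)$.
\begin{enumerate}[(a)]
\item \cite[Ch. VI]{KK} For $v\in V$, we have $\RHom_{\D_{V,v}}(N_v,\widehat{\OO}_{V,v}/\OO_{V,v})=0$.
\item \cite[\S 8.4, Thm. 11.3.3]{KS} If $\Sol(N)$ is constructible for a Whitney stratification, the characteristic varieties of the cohomology modules of $N$ lie in the union of the conormal bundles of the strata.
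\item \cite[Ch. II]{deligne}, \cite{kashiwara} Let $B\subset V$ be a normal crossings divisor, $j$ the inclusion of its complement, and $L$ a local system on the complement. The flat bundle $\OO\otimes L$ has a unique extension $\overline{L}$ to a vector bundle with logarithmic connection whose residues have eigenvalues in
\[
\Pi=\{\lambda\in\C:0\leq\operatorname{Re}\lambda<1\}.
\]
If $z_1,\ldots,z_b$ are local equations of the branches of $B$, then $\overline{L}$ has a local basis in which the connection form is $\sum A_i\,dz_i/z_i$ with constant commuting $A_i$. The module $\overline{L}(*B)$ is regular holonomic, with solution complex $j_!L^{\vee}$.
\end{enumerate}
\end{thm}

We also use GAGA over a germ $V$ \cite[Appendix C]{AbT}. If $W$ is projective over $\OO_V$, analytification is an exact equivalence from coherent sheaves on $W$ to germs of coherent sheaves on $W^{\an}$ along the fiber over $0$. This fiber is compact, so by passing to direct limits we see that analytification is exact and fully faithful on quasi-coherent sheaves. Logarithmic connections on coherent sheaves are linear splittings of a jet sequence, so they too can be algebraized.

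\section{Equisingular models}\label{models}

In this section we lift an admissible stratification to a model, and show that the lift is a Whitney stratification transverse to $X$.

\begin{lem}\label{ploski}
The category of models is cofiltered, and $R=\varinjlim\OO_V$.
\end{lem}

\begin{proof}
P{\l}oski's theorem \cite{ploski, PR} says the following. Let $f(x,y)$ be a system of convergent series and $\hat y(x)$ a formal solution of $f=0$ without constant term. Then there are a convergent solution $y(x,u)$ and formal series $\hat u(x)$, all without constant term, such that $\hat y(x)=y(x,\hat u(x))$. Consequently, any finitely many elements of $\ker(\phi:\OO_V\to R)$ vanish on some model mapping to $V$. In particular, two morphisms of models with the same source and target become equal on a finer model. The product of two models is a model, and every element of $R$ lifts to some model. The lemma follows.
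\end{proof}

A \emph{lift} to $V$ of an $R$-scheme $Z$ is an $\OO_V$-scheme $Z_V$ of finite type whose base change to $R$ is $Z$, and similarly for morphisms. Fix an admissible $\Sigma$. Let $W$ stand for any of the schemes $W_d$ or $W_{de}$, embedded in some $\mathbb{P}^m_{X_d}$, and let the $G_i$ be the components of the given divisor on $W$.

\begin{definition}\label{sigmamodel}
A \emph{$\Sigma$-model} is a model $V$ together with lifts of the chain of the $X_d$, of the finitely many $\Sigma$-closed sets $Y$, and of the closed immersions $G_i\subset W\subset\mathbb{P}^m_{X_d}$, all by closed subschemes. With $U_{d,V}=X_{d,V}\setminus X_{d-1,V}$, we require:
\begin{enumerate}[(M1)]
\item $X_{n,V}=\Spec\OO_V$, and $X_{0,V}=W_{0,V}$ is defined by $n$ elements lifting $x_1,\ldots,x_n$. Each $Y_V\cap U_{d,V}$ is an open and closed subset of $U_{d,V}$.
\item At every closed point $w$ of $W$, there are equations for $W_V$ in $\mathbb{P}^m_{\OO_V}$, and one further equation for each $G_{i,V}$ through $w$, whose images form part of a regular system of parameters of $\mathbb{P}^m_R$ at $w$.
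\item $p_{d,V}$ is an isomorphism over $U_{d,V}$, and the preimage of $X_{d-1,V}$ is, as a set, $B_{d,V}=\bigcup G_{i,V}$.
\item The image of $p_{de,V}$ contains $U_{d,V}$, the scheme-theoretic preimage of $X_{e,V}$ is $\sum a_iG_{i,V}$, and the intersections of the $G_{i,V}$ are smooth over $U_{e,V}$.
\end{enumerate}
\end{definition}

Here we have used that $W$ and $W_V$ have the same closed fiber. A model mapping to a $\Sigma$-model is again a $\Sigma$-model, by base change.

\begin{lem}\label{modelexist}
Every sufficiently fine model is a $\Sigma$-model. Moreover, there is a $\Sigma$-model that is the germ of a smooth algebraic variety, with all the lifts algebraic.
\end{lem}

\begin{proof}
Cover $W$ by finitely many affine open subsets of $\mathbb{P}^m_R$, on each of which $W$ is defined by as many equations as its codimension, and each $G_i$ by one more. At a closed point of $W$, those equations that vanish define a regular subscheme whose codimension is their number. They are therefore part of a regular system of parameters. So (M2) holds as soon as these equations lift to equations of $W_V$ and $G_{i,V}$. This condition and the remaining ones involve finitely many finitely presented objects, and they hold over $R$. By Lemma \ref{ploski} and \cite[\S 8, 17.7.8]{EGAIV}, they hold over a sufficiently fine $\OO_V$.

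By Popescu's theorem \cite{popescu}, $R$ is also a filtered direct limit of smooth $\C$-algebras. The same argument gives lifts over one of these, say $R_0$. Let $V$ be the analytic germ of $\Spec R_0$ at the image of $P$. The map $R_0\to R$ extends to the completion of $R_0$ at that point, hence to $\OO_V$.
\end{proof}

Let $V$ be a $\Sigma$-model, of dimension $n+r$. The lifts of the $x_i$ in (M1) have independent differentials, because their images in $R$ do. We denote them again by $x_i$ and complete them to coordinates $(x_1,\ldots,x_n,y_1,\ldots,y_r)$. Put $T=U_{0,V}^{\an}=\{x=0\}$.

The idea that simultaneous resolution implies the Whitney conditions is due to Teissier \cite{teissier}. We need the following version.

\begin{prop}\label{whitney}
In a small ball about $0$, the $U_{d,V}^{\an}$ are submanifolds of dimension $r+d$. Their connected components form a Whitney stratification, for which every $Y_V^{\an}$ is a union of strata.
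\end{prop}

\begin{proof}
The equations in (M2) have independent differentials at $w$, since their images do. Hence $W_V^{\an}$ is a manifold, and $\sum G_{i,V}^{\an}$ has normal crossings, at every point over $0$. By properness this holds over a ball. The codimension of $W_{d,V}$ in $\mathbb{P}^m_{\OO_V}$ is that of $W_d$ in $\mathbb{P}^m_R$. So by (M3), the analytic subspace $U_{d,V}^{\an}$ is smooth of dimension $r+d$. The assertion about $Y_V^{\an}$ is (M1).

Let $e<d$ and $b\in U_{e,V}^{\an}$. Choose coordinates $(u,v)$ on $V$ near $b$ such that the ideal of $X_{e,V}^{\an}$ is generated by the $v_k$. Write $p$ for $p_{de,V}^{\an}$, and let $w\in p^{-1}(b)$. Let $z_1,\ldots,z_h$ be equations of the $G_{i,V}^{\an}$ through $w$. By (M4), their intersection is submersive over $U_{e,V}^{\an}$, so the functions $z_i$ and $u_j\circ p$ extend to a coordinate system near $w$. Let $\xi_j$ be the coordinate vector field corresponding to $u_j\circ p$.

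Again by (M4), we have $v_k\circ p=z_1^{a_1}\cdots z_h^{a_h}g_k$, where the $g_k$ do not all vanish at $w$. Since $\xi_j$ kills the $z_i$, near $w$ we have
\[
\xi_j(u_k\circ p)=\delta_{jk},\qquad|\xi_j(v_k\circ p)|\leq C\,\|v\circ p\|
\]
for some constant $C$. Finitely many such neighborhoods cover the preimage of a neighborhood of $b$. Every $b'\in U_{d,V}^{\an}$ near $b$ has a preimage under $p$, and there $dp(\xi_j)$ is tangent to $U_{d,V}^{\an}$. Thus the distance from $\partial/\partial u_j$ to $T_{b'}U_{d,V}^{\an}$ is at most a constant times $\|v(b')\|$. This is Verdier's condition (w), which implies Whitney's conditions \cite[1.5]{verdier}. Local finiteness and the frontier condition for the connected components then follow \cite[Ch. II, \S 5]{gibson}.
\end{proof}

Let $D^b_{\Sigma}(V)\subset D^b_c(V)$ consist of the germs constructible for this stratification, and let $D^b_{rh,\Sigma}(\D_V)$ be the subcategory corresponding to it under $\Sol$. Because the stratification is Whitney, $D^b_{\Sigma}(V)$ is stable under tensor products, $\sRHom(-,\C_V)$, and perverse truncation. Therefore $D^b_{rh,\Sigma}(\D_V)$ is stable under tensor products, duality, and taking cohomology modules.

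A \emph{slice} of $V$ is a germ $(X',o)$ of an $n$-dimensional complex submanifold meeting $T$ transversally at the origin. It inherits a Whitney stratification $\Sigma'$. By the Thom-Mather isotopy theorem \cite[Part I, 1.4--1.5]{GM}, all slices are homeomorphic as stratified germs, and $V$ is homeomorphic to $X'\times T$ by a map that preserves strata and is the identity on $X'$. Consequently, restriction is an equivalence
\begin{equation}\label{sliceeq}
D^b_{\Sigma}(V)\xrightarrow{\ \sim\ }D^b_{\Sigma'}(X',o).
\end{equation}
It commutes with tensor products and with $\sRHom(-,\C)$, and $F[n+r]$ is perverse if and only if $F|_{X'}[n]$ is perverse.

\section{Restriction to a formal slice}\label{slice}

Our goal in this section is the following analogue of \eqref{sliceeq}, in which the holomorphic slice $X'$ is replaced by $X$.

\begin{thm}\label{faithful}
Let $V$ be a $\Sigma$-model. The functor $\phi^*$ carries $D^b_{rh,\Sigma}(\D_V)$ into $D^b_h(\D)$. On this category it is fully faithful, and it commutes with duality and with taking cohomology modules.
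\end{thm}

We first prove a formal version of the Cauchy-Kovalevskaya-Kashiwara theorem. Let $S=R[[s_1,\ldots,s_r]]$ and $\delta_j=\partial/\partial s_j$. Let $\D'\subset\D_S$ be the subring generated by $S$ and the $\partial/\partial x_i$. It is Noetherian of finite global dimension, since its associated graded ring is a polynomial ring over $S$. The subring $\C[[s]]$ is central in $\D'$, and
\[
\D'/(s)=\D,\qquad\D_S=\bigoplus_{\alpha}\D'\delta^{\alpha}.
\]
Call a bounded complex $Q$ of $\D_S$-modules \emph{relatively finite} if its cohomology is finitely generated over $\D'$. Such a complex is perfect over $\D'$. Write $Q|_X=R\otimes_SQ=\D\otimes_{\D'}Q$.

Suppose that $Q$ is a bounded complex of projective $\D_S$-modules and $Q'$ is any bounded complex. The $\delta_j$ act by commutators on $K=\Hom_{\D'}(Q,Q')$, making it a complex of $\C[[s]]$-modules with integrable connection. The inclusion into the cohomological Koszul complex,
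\begin{equation}\label{koszul}
\Hom_{\D_S}(Q,Q')\longrightarrow\Kos(\delta;K),
\end{equation}
is a quasi-isomorphism. Indeed, it suffices to take $Q=\D_S$ and $Q'$ a module. Then $K=\prod_{\alpha}Q'$, and $\delta_j$ sends $(q_{\alpha})$ to $(\delta_jq_{\alpha}-q_{\alpha+e_j})$. Thus $\delta_r$ is surjective, its kernel is identified with the product over those $\alpha$ with $\alpha_r=0$, and we conclude by induction on $r$.

\begin{prop}\label{CK}
Let $Q$ be relatively finite.
\begin{enumerate}[(a)]
\item If $Q$ is a module, then $Q|_X$ is a finitely generated $\D$-module in degree zero.
\item There is a natural isomorphism $Q^*|_X\simeq(Q|_X)^*$.
\item If $Q^*\otimes_SQ'$ is also relatively finite, then the restriction map
\[
\RHom_{\D_S}(Q,Q')\to\RHom_{\D}(Q|_X,Q'|_X)
\]
is an isomorphism.
\end{enumerate}
\end{prop}

\begin{proof}
(a) The $s_r$-power torsion of $Q$ is a $\D_S$-submodule. It is finitely generated over $\D'$, so it is killed by some $s_r^k$. Taking commutators with $\delta_r$ repeatedly shows that it is zero. The quotient $Q/s_rQ$ is relatively finite over the ring with one variable fewer, and (a) follows by induction.

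(b) Represent $Q$ by a bounded complex of projective $\D_S$-modules, and take $Q'=\D_S$ in \eqref{koszul}. Put
\[
K_k=\Hom_{\D'}\Bigl(Q,\bigoplus_{|\alpha|\leq k}\D'\delta^{\alpha}\Bigr).
\]
Since $Q$ is perfect over $\D'$, the inclusion $\bigcup_kK_k\subset K$ is a quasi-isomorphism. We have $\delta_jK_k\subset K_{k+1}$. On $\gr K=K_0\otimes_{\C}\C[\sigma_1,\ldots,\sigma_r]$, the operator $\delta_j$ induces multiplication by $\sigma_j$. Since the $\sigma_j$ form a regular sequence, the inclusion $K_0[-r]\to\Kos(\delta;K)$ in top Koszul degree is a quasi-isomorphism of complexes of right $\D'$-modules. After transposition, this says that over $\D'$
\begin{equation}\label{reldual}
Q^*\simeq\RHom_{\D'}(Q,\D')[n].
\end{equation}
Duality for perfect complexes commutes with the base change $\D'\to\D$, which proves (b).

(c) Represent both $Q$ and $Q'$ by bounded complexes of projective $\D_S$-modules. Then $K=\Hom_{\D'}(Q,Q')$ is a bounded complex of flat $\C[[s]]$-modules, since products of flat modules over a Noetherian ring are flat. Moreover, $K/(s)K$ represents $\RHom_{\D}(Q|_X,Q'|_X)$. Under \eqref{koszul}, the map in (c) becomes the map $\Kos(\delta;K)\to K/(s)K$ given by projecting to Koszul degree zero and reducing modulo $(s)$.

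The identity \eqref{homformula} holds, with the same proof, for the ring $\D'$. Together with \eqref{reldual}, it gives an isomorphism
\[
K\simeq S\otimes_{\D'}(Q^*\otimes_SQ')[-n]
\]
in the derived category of $\C[[s]]$-modules. By hypothesis, $Q^*\otimes_SQ'$ is perfect over $\D'$. The right-hand side is therefore represented by a bounded complex of $\C[[s]]$-linear direct summands of finite sums of copies of $S$. Hence $K$ is derived $(s)$-complete. Since its terms are flat, the map from $K$ to its termwise $(s)$-adic completion $\widehat{K}$ is a quasi-isomorphism. This map commutes with the $\delta_j$, so we may replace $K$ by $\widehat{K}$.

On each term of $\widehat{K}$, the Taylor operator $\sum_{\alpha}(-s)^{\alpha}\delta^{\alpha}/\alpha!$ converges and projects onto the horizontal elements. It identifies $\widehat{K}$ with $(K/(s)K)[[s]]$, on which the $\delta_j$ act by differentiating with respect to $s_j$. The formal Poincar\'e lemma now proves (c).
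\end{proof}

\begin{proof}[Proof of Theorem \ref{faithful}]
Let $S=\widehat{\OO}_V=\C[[x,y]]$ and put $s_j=y_j-\phi(y_j)(x)$. Then $S=R[[s]]$, and $\phi$ extends to the quotient map $S\to S/(s)=R$. For $N\in D^b_{rh,\Sigma}(\D_V)$, put $\widehat{N}=S\otimes_{\OO_V}N$, so that $\phi^*N=\widehat{N}|_X$. By flatness, $N\mapsto\widehat{N}$ is exact and commutes with duality and tensor products.

We claim that $\widehat{N}$ is relatively finite. We may assume that $N$ is a module with a good filtration. Then $\gr\widehat{N}$ is finitely generated over $S[\xi,\sigma]$, where $\xi$ and $\sigma$ are the cotangent coordinates belonging to $(x,s)$. By Theorem \ref{analytic}(b), the fiber of the characteristic variety over $0$ lies in the conormal space of $T$. This space is spanned by the $dx_i$, so it is defined by $\sigma=0$. Thus the $\sigma_j$ act nilpotently on $\gr\widehat{N}/(x,s)\gr\widehat{N}$, which is consequently finitely generated over $\C[\xi]$. By Nakayama's lemma in each degree, $\gr\widehat{N}$ is finitely generated over $S[\xi]$. The claim follows.

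By parts (a) and (b) of Proposition \ref{CK}, $\phi^*$ commutes with cohomology and duality. If $N$ is a module, then $\phi^*N$ is finitely generated and its dual $\phi^*(N^*)$ is concentrated in degree zero. So $\phi^*N$ is holonomic.

Finally, let $N_1,N_2\in D^b_{rh,\Sigma}(\D_V)$. The complex $N_3=N_1^*\otimes N_2$ belongs to the same category. The map induced by $\phi^*$ factors as
\[
\RHom_{\D_V}(N_1,N_2)\to\RHom_{\D_S}(\widehat{N}_1,\widehat{N}_2)\to\RHom_{\D}(\phi^*N_1,\phi^*N_2).
\]
The second arrow is an isomorphism by Proposition \ref{CK}(c), since $\widehat{N}_1$ and $\widehat{N}_3$ are relatively finite. The cone of the first arrow is
\[
\RHom_{\D_V}(N_1,N_2\otimes S/\OO_V)\simeq\RHom_{\D_V}(N_3^*,S/\OO_V),
\]
where we have applied \eqref{homformula} twice. This vanishes by Theorem \ref{analytic}(a).
\end{proof}

\section{Regular connections on a stratum}\label{connections}

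In this section we show that every regular connection on $U_d$ comes from any given $\Sigma$-model. We first extend the connection logarithmically to $W_d$, and then transport it to the model along the closed fiber.

Fix $d\geq1$ and write $U$, $W$, $B$ for $U_d$, $W_d$, $B_d$. Let $E\subset B$ be the reduced closed fiber. All closed points of $W$ lie on $E$. By \emph{coordinates} at a closed point $w$ we mean a regular system of parameters $z_1,\ldots,z_d$ such that, near $w$,
\[
E=\{z_1\cdots z_a=0\},\qquad B=\{z_1\cdots z_b=0\},\qquad 1\leq a\leq b\leq d.
\]
The $dz_i$ form a basis of $\Omega_W$ near $w$, and we put $\theta_i=z_i\,\partial/\partial z_i$. A \emph{logarithmic bundle} is a vector bundle with an integrable connection having logarithmic poles along $B$. A basis over $\widehat{\OO}_{W,w}=\C[[z]]$ is \emph{normal} if the $\theta_i$ act on it by constant matrices $A_i$ with eigenvalues in $\Pi$, and $A_i=0$ for $i>b$.

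For complex varieties, the next proposition is due to Deligne \cite{deligne}. Related formal results appear in \cite{GL, AB, kedlaya}. The usual test by transversal curves is not available to us, since a component of $B$ not contained in $E$ has no closed points outside $E$.

\begin{prop}\label{logext}
A connection $\E$ on $U$ is regular if and only if it extends to a logarithmic bundle on $W$. In that case there is such an extension $\overline{\E}$ having a normal basis at every closed point, for any choice of coordinates.
\end{prop}

\begin{proof}
An arc whose generic point maps into $U$ lifts to $W$ by properness, and a logarithmic bundle pulls back to a lattice stable under $t\,d/dt$. This proves one implication. For the other, suppose that $\E$ is regular.

\emph{Step 1: at the generic point $\eta$ of each component of $B$, there is a lattice stable under logarithmic vector fields.} Choose coordinates at a closed point $w$ of this component, renumbered for this step so that the component is $\{z_1=0\}$. Choose a basis $e_1,\ldots,e_{\rho}$ of $\E$ over the function field. Let $h\in\OO_{W,w}$ be a common denominator for the matrices of the $\theta_i$, and let $\Theta_{\alpha}$ be the matrix expressing the $\theta^{\alpha}(e_j)$ in this basis.

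For $u\in\mathbb{Z}_{>0}^d$, let $v_u$ be the monomial valuation of $\C[[z]]$ with $v_u(z_i)=u_i$. Along the arc $z_i=c_it^{u_i}$, the operator $\sum u_i\theta_i$ becomes $\vartheta=t\,d/dt$. For general $c\in\C^d$, the order along this arc agrees with $v_u$ on any prescribed finite set of functions. By Fuchs's criterion, applied to the submodule generated by $e_j$, every $\vartheta^ke_j$ lies in the $\C[[t]]$-span of the $\vartheta^le_j$ with $l<\rho$. These have poles of order at most $(\rho-1)v_u(h)$. Hence, for all $u$ and $k$, we have entrywise
\begin{equation}\label{fuchs}
v_u\Bigl(\sum_{|\alpha|=k}u^{\alpha}\,\frac{k!}{\alpha!}\,h^{\rho-1}\Theta_{\alpha}\Bigr)\geq0.
\end{equation}

Fix $k$ and a matrix position. Write the corresponding entries of $\frac{k!}{\alpha!}h^{\rho-1}\Theta_{\alpha}$ as $f_{\alpha}/g$, with $f_{\alpha},g\in\C[[z]]$, and suppose that the $f_{\alpha}$ are not all zero. Let $\mu$ be the lexicographically least exponent occurring in some $f_{\alpha}$, and let $\nu$ be the least one occurring in $g$. We claim that $\mu\geq\nu$ lexicographically. Suppose not. For $u_1\gg\cdots\gg u_d>0$ we then have
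\[
\langle u,\mu\rangle<\langle u,\nu\rangle=v_u(g).
\]
By Dickson's lemma, these conditions follow from finitely many strict linear inequalities in $u$, so they hold on a nonempty open cone. The integer points of this cone are Zariski dense. At one of them, the coefficient of $z^{\mu}$ in $\sum u^{\alpha}f_{\alpha}$ is therefore nonzero, which contradicts \eqref{fuchs}.

It follows that $\ord_{z_1}f_{\alpha}\geq\mu_1\geq\nu_1=\ord_{z_1}g$. Thus no $h^{\rho-1}\Theta_{\alpha}$ has a pole at $\eta$, and the elements $\theta^{\alpha}(e_j)$ span a lattice $\Lambda$ over $\OO_{W,\eta}$ that is stable under all the $\theta_i$.

\emph{Step 2: normalization of the residues.} The residue of $\theta_1$ on $\Lambda/z_1\Lambda$ commutes with $\theta_2,\ldots,\theta_d$. The coefficients of its characteristic polynomial are therefore killed by these derivations, and so belong to $\C$. Replacing $\Lambda$ by the kernel of its projection onto the generalized $\lambda$-eigenspace of the residue replaces $\lambda$ by $\lambda+1$. Replacing $\Lambda$ by $z_1^{-1}\Lambda$ lowers all eigenvalues by one. So we may assume that all eigenvalues lie in $\Pi$.

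Do this for each component of $B$. Let $\overline{\E}$ be the sheaf on $W$ of those sections of $\E$ that belong to all the chosen lattices. It lies between two twists, by multiples of $B$, of any reflexive coherent extension of $\E$, so it is coherent. It is reflexive, being the intersection of its stalks in codimension one. It is also stable under logarithmic vector fields.

\emph{Step 3: normal bases.} Choose coordinates at a closed point $w$. Let $H$ be the completed stalk of $\overline{\E}$, a reflexive module over $(\C[[z]],\n)$. The residue of $\theta_i$ at the generic point of $\{z_i=0\}$ has eigenvalues in $\Pi$. For $i>b$ it is zero, because $\theta_iH\subset z_iH$.

The commuting operators $\theta_i$ decompose each finite-dimensional space $H/\n^kH$ into generalized eigenspaces, indexed by weights $\lambda\in\C^d$. A weight of $\n^kH/\n^{k+1}H$ is the sum of a weight of $H/\n H$ and some $\beta\in\mathbb{N}^d$ with $|\beta|=k$. So each weight occurs for only finitely many $k$. We obtain $H=\prod_{\lambda}H_{\lambda}$ with all $H_{\lambda}$ finite-dimensional, and $H^0=\bigoplus_{\lambda\in\Pi^d}H_{\lambda}$ is finite-dimensional as well.

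Let $0\neq v\in H_{\lambda}$, and let $\beta_i$ be the order of $v$ along $\{z_i=0\}$. Then $\lambda_i-\beta_i$ is an eigenvalue of the residue of $\theta_i$, so it lies in $\Pi$. By reflexivity, $z^{-\beta}v\in H$, and this element lies in $H^0$. Since $H$ is torsion-free and the translates $\beta+\Pi^d$ are disjoint, we conclude that
\[
H=\prod_{\beta\in\mathbb{N}^d}z^{\beta}H^0=\C[[z]]\otimes_{\C}H^0.
\]
For $i>b$ we have $\theta_iH^0\subset H^0\cap z_iH=0$. Thus any basis of $H^0$ is a normal basis. In particular, $\overline{\E}$ is locally free.
\end{proof}

Let $V$ be a $\Sigma$-model and let $L$ be a local system on $U_{d,V}^{\an}$, defined near $0$. By Theorem \ref{analytic}(c) and GAGA, $\overline{L}$ is a logarithmic bundle on the scheme $W_V$. Pulling back to $W$ and restricting to $U$, we obtain a connection $\E_d(L)$, which is regular by Proposition \ref{logext}.

\begin{prop}\label{existence}
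Every regular connection on $U_d$ is isomorphic to $\E_d(L)$ for some $L$.
\end{prop}

\begin{proof}
Let $\overline{\E}$ be as in Proposition \ref{logext}. The compact space $E^{\an}$ is also the fiber of $W_V^{\an}$ over $0$. It carries two sheaves of rings,
\[
\OO=\OO_{W_V^{\an}}|_{E^{\an}}\qquad\text{and}\qquad\A=\varprojlim_k\OO_{(kE)^{\an}},
\]
where the divisor $kE\subset W$ is regarded as a projective scheme over $\C$. The morphisms $kE\to W\to W_V$ give a homomorphism $\OO\to\A$. We will descend $\A\otimes\overline{\E}$ to $\OO$.

At $w\in E^{\an}$, choose coordinates in which $z_1,\ldots,z_b$ are the images of local equations of the components of $B_V$, as (M2) allows. We use the same letters for those equations. On a Zariski neighborhood of $w$ independent of $k$, the map $z$ is \'etale from $kE$ to the hypersurface $\{(z_1\cdots z_a)^k=0\}\subset\C^d$. For a small polydisc $\Delta$, it therefore identifies a neighborhood $\Omega$ of $w$ in $(kE)^{\an}$ with the part of this hypersurface in $\Delta$, for all $k$ at once. Thus
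\[
\A(\Omega)=\varprojlim_k\OO(\Delta)/(z_1\cdots z_a)^k.
\]
Explicitly, $\A(\Omega)$ consists of those $f\in\C[[z]]$ such that, for every $i\leq a$ and every $k$, the coefficient of $z_i^k$ in $f$ converges on $\Delta_i=\Delta\cap\{z_i=0\}$. In particular, a germ of $\A$ is determined by its Taylor series.

We first show that a normal basis at $w$ is a basis of $\A\otimes\overline{\E}$ near $w$. We may assume that $\Omega$ lies in a Zariski open set on which $\overline{\E}$ is trivial. Let $g\in\mathrm{GL}_{\rho}(\C[[z]])$ express the normal basis in this trivialization. Then $\theta_jg=gA_j-\Gamma_jg$, where the connection matrices $\Gamma_j$ have entries in $\A(\Omega)$. Fix $i\leq a$ and $k$. The coefficients of $1,z_i,\ldots,z_i^k$ in the entries of $g$ form a vector $v$ of power series in the other variables. It satisfies
\[
\Bigl(\sum_{j\neq i}\theta_j\Bigr)v=Cv
\]
for a matrix $C$ holomorphic on $\Delta_i$. In terms of homogeneous components, this reads
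\[
(l-C_0)v_l=\sum_{j=1}^lC_jv_{l-j}.
\]
For the supremum norm on any smaller closed polydisc, $\sum_j\|C_j\|$ is finite. Hence $\|v_l\|\leq\max_{j<l}\|v_j\|$ for all large $l$. The $v_l$ are thus bounded on every smaller polydisc, and by homogeneity $\sum v_l$ converges locally uniformly on all of $\Delta_i$. So $g$ has entries in $\A(\Omega)$. It is invertible near $w$, since $\det g(0)\neq0$.

Let $\F_w$ be the free $\OO$-module near $w$ with connection form $\sum_{i\leq b}A_i\,dz_i/z_i$. We have constructed horizontal isomorphisms
\begin{equation}\label{localiso}
\A\otimes_{\OO}\F_w\simeq\A\otimes\overline{\E}
\end{equation}
on an open cover of $E^{\an}$.

To glue them, let $\F$ and $\F'$ be germs of logarithmic bundles on $W_V^{\an}$ at any point of $E^{\an}$, whose residues have eigenvalues in $\Pi$. We claim that every horizontal map $\A\otimes\F\to\A\otimes\F'$ comes from a unique horizontal map $\F\to\F'$. Choose coordinates as above, and bases as in Theorem \ref{analytic}(c), with matrices $A_i$ and $A_i'$ (zero for $i>b$). The Taylor series $\sum g_{\beta}z^{\beta}$ of a horizontal map satisfies
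\[
\beta_ig_{\beta}=g_{\beta}A_i-A_i'g_{\beta}
\]
for all $i$. No two elements of $\Pi$ differ by a nonzero integer, so $g_{\beta}=0$ for $\beta\neq0$. The horizontal maps over $\A$ are therefore the constant matrices intertwining the $A_i$ with the $A_i'$. The same computation applies on $W_V^{\an}$, and the claim follows.

By the claim, the transition isomorphisms defined by \eqref{localiso} descend to $\OO$ and satisfy the cocycle condition. The $\F_w$ glue to a logarithmic bundle $\F$ on the germ of $W_V^{\an}$ along $E^{\an}$. By properness, it is defined over a ball about $0$. By the uniqueness in Theorem \ref{analytic}(c), $\F=\overline{L}$, where $L$ is the local system of its horizontal sections on $U_{d,V}^{\an}$.

The pullback of $\overline{L}$ to $W$ is isomorphic to $\overline{\E}$ on every $(kE)^{\an}$, compatibly in $k$. By GAGA over $\C$ and the theorem on formal functions, these isomorphisms come from an isomorphism on $W$. It is horizontal, because it is so on the completed stalks at all closed points.
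\end{proof}

For $d=0$ we define $\E_0(L)$ in the same way, using $W_{0,V}^{\an}=T$. A connection on $U_0$ is a finite-dimensional $\C$-space, so Proposition \ref{existence} holds in this case with $L$ constant.

\section{The proofs of Theorems \ref{thmA} and \ref{thmB}}\label{proofs}

In this section we determine the essential image of the functor of Theorem \ref{faithful}, and then pass to the limit over all models.

\begin{lem}\label{strata}
Let $V$ be a $\Sigma$-model, $N\in D^b_{rh,\Sigma}(\D_V)$, and $F=\Sol(N)$. Let $L_d^j$ be the dual of the local system $\mathcal{H}^j(F)|_{U_{d,V}^{\an}}$. Then
\[
\mathcal{H}^{-j}\bigl((\phi^*N)|_{U_d}\bigr)\simeq\E_d(L_d^j).
\]
In particular, $\phi^*N$ is $\Sigma$-smooth and regular.
\end{lem}

\begin{proof}
Let $G$ be the derived inverse image of $N$ on the scheme $W_{d,V}$, localized along $B_{d,V}$. By Theorem \ref{classical}, $G^{\an}$ is regular holonomic, and its solution complex is the extension by zero of $F|_{U_{d,V}^{\an}}$. Apply Theorem \ref{analytic}(c) to the cohomology sheaves of this extension by zero. It shows that $\mathcal{H}^{-j}(G^{\an})\simeq\overline{L_d^j}(*B_{d,V})$. By GAGA for quasi-coherent sheaves, the same isomorphism holds on $W_{d,V}$. Hence the cohomology sheaves of $N|_{U_{d,V}}$ are the restrictions of the $\overline{L_d^j}$. They are locally free, so their formation commutes with the inverse image along $U_d\to U_{d,V}$.
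\end{proof}

\begin{thm}\label{modelequiv}
For every $\Sigma$-model $V$, the functor $\phi^*:D^b_{rh,\Sigma}(\D_V)\to D^b_{rh,\Sigma}(\D)$ is an equivalence. Its image contains $J_d(\E)$ for every regular connection $\E$ on $U_d$.
\end{thm}

\begin{proof}
By Theorem \ref{faithful} and Lemma \ref{strata}, the functor is well-defined and fully faithful. Its essential image is therefore a triangulated subcategory of $D^b(\D)$. By Lemma \ref{devissage}(a), it is enough to prove the second assertion.

Write $\E=\E_d(L)$ by Proposition \ref{existence}. Let $F\in D^b_{\Sigma}(V)$ be the extension by zero of $L^{\vee}$, and choose $N$ with $\Sol(N)=F$. By Lemma \ref{strata}, the restriction of $\phi^*N$ is $\E$ on $U_d$ and zero on every other $U_e$. Lemma \ref{devissage}(b) gives $\phi^*N\simeq J_d(\E)[d-n]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Take an algebraic $\Sigma$-model $V$ (Lemma \ref{modelexist}), with algebraic coordinates $(x,y)$. Let $X'$ be the slice $\{y=\tau(x)\}$, where $\tau$ is any vector of polynomials without constant term. Define $\Sol_{\Sigma}$ to be the composite of the inverse of $\phi^*$, the functor $\Sol$, and the restriction \eqref{sliceeq}. Put $Y'=Y_V^{\an}\cap X'$.

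The functor $\phi^*$ commutes with tensor products, and the \v{C}ech complex shows that $\phi^*\RG_{Y_V}(\OO_V)=\RG_Y(R)$. By Theorem \ref{faithful}, $\phi^*$ is faithful and commutes with duality and cohomology. In particular, $N$ is a module if and only if $\phi^*N$ is. All the assertions now follow from Theorem \ref{classical} and the properties of \eqref{sliceeq}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Let $V_0$ be any model and let $N_1,N_2\in D^b_{rh}(\D_{V_0})$. Choose a chain of closed analytic germs $Z_k\subset V_0$ on whose successive differences both solution complexes have locally constant cohomology. Choose an admissible $\Sigma$ for which the preimages of the $Z_k$ in $X$ are $\Sigma$-closed. On a sufficiently fine $\Sigma$-model $V\to V_0$, the preimages of the $Z_k$ agree, as sets, with the chosen lifts of these closed subsets. The inverse images of $N_1$ and $N_2$ then belong to $D^b_{rh,\Sigma}(\D_V)$.

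By Theorem \ref{modelequiv}, applied to all such $V$, the functors $\phi^*$ define a fully faithful functor
\[
\varinjlim_VD^b_{rh}(\D_V)\longrightarrow D^b_{rh}(\D).
\]
It is essentially surjective by Lemma \ref{admexist} and Theorem \ref{modelequiv}. Since $\Sol$ commutes with inverse images, its source is anti-equivalent to $D^b_c(X)$. This defines $\Sol_X$.

If $f:R\to R'$ is a local homomorphism of formal power series rings, then $(V,f\circ\phi)$ is a model of $\Spec R'$. This defines the inverse image functor on $D^b_c$, and its compatibility with $\Sol_X$ is the identity $R'\otimes_R\phi^*N=(f\circ\phi)^*N$. The rest of (a) follows as in the proof of Theorem \ref{thmB}. By Theorem \ref{faithful}, modules correspond to perverse objects, and $D^b_{rh}(\D)$ is stable under duality and taking cohomology. Since it is triangulated, this proves all of (b) except for the statement on subquotients. It also shows that kernels and cokernels of maps of regular holonomic modules are regular.

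Let $M'$ be a submodule of a regular holonomic module $M\neq0$. We show that $M'$ is regular by induction on $d=\dim\Supp M$. Choose an admissible $\Sigma$ for which $M$ and $M'$ are $\Sigma$-smooth and $\Supp M$ is $\Sigma$-closed, so that $\Supp M\subset X_d$. On $X\setminus X_{d-1}$ we have $M=i_+\E$ and $M'=i_+\E'$ for connections $\E'\subset\E$ on $U_d$. The connection $\E/\E'$ is regular, so $J_d(\E/\E')$ is regular holonomic by Theorem \ref{modelequiv}. Hence
\[
M''=\ker\bigl(M\to H^0J_d(\E/\E')\bigr)
\]
is regular. It contains $M'$, and $M''/M'$ is supported on $X_{d-1}$. If $d=0$, we are done. Otherwise, $(M''/M')^*$ is a submodule of $\Gamma_{X_{d-1}}((M'')^*)$, which is regular by (a). By induction, $(M''/M')^*$ is regular. Therefore so are $M''/M'$, $M'$, and $M/M'$.
\end{proof}

\section{The topology of a complete local ring}\label{topology}

In this section we prove Theorems \ref{thmC} and \ref{thmD}. To compare the germs $Y'$ arising from different choices, we use a weaker notion than that of a $\Sigma$-model.

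\begin{definition}
A \emph{Whitney model} of a nonempty closed subset $Y\subset X$ consists of a model $V$, a closed analytic germ $Y_V^{\an}\subset V$ whose preimage in $X$ is the set $Y$, and a Whitney stratification of $V$. We require that $Y_V^{\an}$ be a union of strata, and that the stratum $T$ through $0$ be defined by $n$ functions whose images generate $\m$. A \emph{slice} of $Y$ is the intersection of $Y_V^{\an}$ with an $n$-dimensional complex submanifold transverse to $T$ at $0$.
\end{definition}

By Proposition \ref{whitney}, a $\Sigma$-model is a Whitney model of every nonempty $\Sigma$-closed set.

\begin{prop}\label{toptype}
Let $A=R/I$ and $Y=\Spec(A)$. The homeomorphism type of a slice of $Y$ depends only on the $\C$-algebra $A$. If $I$ is generated by convergent series, it is that of the analytic germ they define.
\end{prop}

\begin{proof}
In a fixed Whitney model, all slices are homeomorphic \cite[Part I, 1.4]{GM}. Let $\psi:V'\to V$ be a morphism from a model to a Whitney model. The pullbacks of the equations of $T$ have independent differentials, because their images generate $\m$. So $\psi$ is transverse to $T$, and hence, by Whitney's condition (a), to all strata near $0$. The preimages of the strata make $V'$ a Whitney model, and $\psi$ maps each slice in $V'$ isomorphically onto a slice in $V$. Given two Whitney models, Lemma \ref{ploski} provides a model mapping to both, on which the two preimages of $T$ coincide and the two preimages of $Y_V^{\an}$ coincide. This proves independence of the Whitney model.

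The definition is invariant under automorphisms of $R$. As in \cite[\S 2.3]{switala}, two presentations of $A$ are both dominated by their completed tensor product, so it remains to compare $(R,I)$ with $(R[[z]],(I,z))$. If $V$ is a Whitney model for the former, then $V\times\C$, with the subset $Y_V^{\an}\times\{0\}$ and the product stratification for $\C=\{0\}\cup\C^{\times}$, is one for the latter. The two have a slice in common.

Finally, if $I$ has convergent generators, take $V=(\C^n,0)$ with the inclusion $\C\{x\}\subset R$. Any Whitney stratification compatible with the analytic germ and having $\{0\}$ as a stratum makes $V$ a Whitney model, whose only slice is that germ.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
The first two assertions follow from Proposition \ref{toptype}. The modules $H^q_I(R)$ and their subquotients are regular by Theorem \ref{thmA}. Choose an admissible $\Sigma$ for which $Y$ is $\Sigma$-closed and the composition factors of all $H^q_I(R)$ are $\Sigma$-smooth. Put
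\[
\DR(M)=\sRHom(\Sol_{\Sigma}(M),\C_{X'})[n].
\]
By Theorem \ref{thmB} and Verdier duality, this is a covariant equivalence from $D^b_{rh,\Sigma}(\D)$ to $D^b_{\Sigma'}(X',o)$ that carries the standard truncation to the perverse truncation. Since $\Sol_{\Sigma}(R)=\C_{X'}$, we have natural isomorphisms
\begin{equation}\label{stalk}
H^i_{dR}(M)=\Hom(R,M[i])\simeq\Hom(\Sol_{\Sigma}(M),\C_{X'}[i])=\mathcal{H}^{i-n}(\DR(M))_o.
\end{equation}
Moreover, $\DR(\RG_Y(R))=\sRHom(\C_{Y'},\C_{X'})[n]=\omega_{Y'}[-n]$, and therefore $\DR(H^{n-q}_I(R))=K^q$.

Taking $M=\RG_Y(R)$ in \eqref{stalk} gives
\[
H_i^{dR}(Y)\simeq\mathcal{H}^{-i}(\omega_{Y'})_o=H_i(Y',Y'\setminus o;\C).
\]
The statement for cohomology follows from Hartshorne's duality between $H_i^{dR}(Y)$ and $H^i_{P,dR}(Y)$ \cite[Thm. III.2.1]{derham}. This proves (a).

By \cite[\S 2.3]{switala}, the Hodge-de Rham spectral sequence comes from the double complex $\Gamma_I(\mathcal{I}^{\bullet})\otimes\Omega_R^{\bullet}$, filtered by the degree of forms. Here $\mathcal{I}^{\bullet}$ is the Cousin resolution of $R$, and $\Gamma_I(\mathcal{I}^{\bullet})$ is a complex of $\D$-modules representing $\RG_Y(R)$. By d\'ecalage \cite[1.3.4, 1.4.8]{hodge2}, this spectral sequence agrees from $E_2$ on with the one obtained by applying $H^*_{dR}$ to the truncations of $\RG_Y(R)$. The functor $\DR$ carries these to the perverse truncations of $\omega_{Y'}[-n]$, so (b) follows from \eqref{stalk}.

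The number $\lambda_{p,q}(A)$ is the number of copies of $H^n_{\m}(R)$ in $H^p_{\m}(H^{n-q}_I(R))$ \cite{lyubeznik}. Since $\Sol_{\Sigma}(\RG_PM)=\Sol_{\Sigma}(M)\otimes\C_{\{o\}}$, we have $\DR(\RG_PM)=\RG_{\{o\}}\DR(M)$. In particular, $\DR(H^n_{\m}(R))=\C_{\{o\}}$. This gives the formula for $\lambda_{p,q}(A)$. Finally, a composition series of $H^{n-q}_I(R)$ is carried to a composition series of $K^q$ in the category of germs of $\Sigma'$-constructible perverse sheaves. That category is closed under subquotients among all germs of perverse sheaves, so the lengths agree.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmD}]
The invariants in question are unchanged by a flat local extension of regular local rings in which the maximal ideal generates the maximal ideal. We may thus assume that $R_1=k[[x_1,\ldots,x_n]]$. The coefficients of a finite set of generators of $I_1$ lie in a countable subfield $k_0\subset k$, which embeds in $\C$. Using the extensions $k_0[[x]]\to k[[x]]$ and $k_0[[x]]\to\C[[x]]$, we reduce to the case of an ideal $I\subset R$.

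Let $Y=\Spec(R/I)$ and choose $\Sigma$ as in the proof of Theorem \ref{thmC}. Let $F_{\bullet}$ be the minimal free resolution of $R/I$. In the proof of Lemma \ref{modelexist}, we may choose the smooth algebra $R_0$ so that $F_{\bullet}$ lifts to a complex of free $R_0$-modules whose first matrix defines $Y_V$ as a set. Take the slice $X'=\{y=\tau(x)\}$, where $\tau$ is the truncation of $\phi(y)$ at a high order $l$. Let $R'$ be the algebraic local ring of $X'$ at $o$, so that $\widehat{R'}=\C[[x]]$. Let $F'_{\bullet}$ be the restriction of the lifted complex to $R'$, and define $I'$ by $H_0(F'_{\bullet})=R'/I'$.

The completion of $F'_{\bullet}$ is congruent to $F_{\bullet}$ modulo $\m^l$. By \cite{eisenbud}, a complex that is congruent to a given finite free resolution modulo a sufficiently high power of $\m$ is again a resolution. So for large $l$, the complex $F'_{\bullet}$ is the minimal free resolution of $R'/I'$, and the Betti numbers agree.

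The zero set of $I'$ is $Y'$. By Theorem \ref{classical} on $X'$, the analytification of $H^{n-q}_{I'}(R')$ corresponds to the same perverse sheaf $K^q$ as $H^{n-q}_I(R)$ does. Both modules therefore vanish exactly when the germ of $K^q$ is zero. The Lyubeznik numbers of both rings equal $\dim H^p_{\{o\}}(K^q)$, by the computation in the proof of Theorem \ref{thmC}(c).
\end{proof}

\section{Some open questions}\label{openqs}

We close with two questions on the scope of the correspondence.

Regularity cannot be omitted from Theorem \ref{faithful}. Already for $n=1$, the Stokes phenomenon gives nonsplit extensions of convergent meromorphic connections that split over $R$. They remain nonsplit on every finer model, because a morphism of models $V\to(\C,0)$ has a holomorphic section. This does not rule out an existence statement.

\begin{question}
Is every holonomic $\D$-module isomorphic to $\phi^*N$ for some model $V$ and some holonomic $\D_V$-module $N$?
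\end{question}

The second question concerns non-local schemes. Hartshorne's local theory also applies to schemes of finite type over a complete local ring, and we have not treated $\D$-modules on such schemes beyond the connections of section \ref{connections}.

\begin{question}
Does Theorem \ref{thmA} extend to all regular schemes of finite type over $R$, compatibly with direct images, and to smooth rigid analytic spaces over $\C((t))$ with their continuous $\C$-linear differential operators?
\end{question}

\end{document}
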